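\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\re}{\operatorname{Re}}

\title[The degrees of Donaldson divisors]{The degrees of Donaldson divisors on closed 4-manifolds are unbounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Donaldson's theorem, a closed symplectic manifold whose class $[\omega]$ is integral contains a symplectic hypersurface dual to $k[\omega]$ for large $k$. We show that in dimension four the least such $k$ has no universal bound. It cannot even be bounded in terms of $[\omega]^2$ and $K_\omega\cdot[\omega]$, so the Koll\'ar--Matsusaka theorem has no symplectic counterpart. The examples are products of two Riemann surfaces, with forms obtained by perturbing holomorphically tamed symplectic forms away from a canonical curve. On compact ball quotients, we show that the degree is already unbounded among holomorphically tamed forms.
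\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{A symplectic version of Matsusaka's theorem}
In algebraic geometry, a line bundle $L$ is ample if some multiple $kL$ embeds the variety in projective space. Matsusaka's big theorem \cite{Matsusaka}, in the form given to it by Koll\'ar and Matsusaka \cite{KM}, says that two intersection numbers control which multiple is needed.

\begin{theorem}[Koll\'ar--Matsusaka]\label{thm:KM}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n$. There is an integer $k_0$, depending only on $n$, $L^n$ and $K_X\cdot L^{n-1}$, such that $kL$ is very ample for all $k\geq k_0$.
\end{theorem}

An explicit $k_0$ for surfaces can be found in \cite{FdB}. By Bertini's theorem, the class $kc_1(L)$ is then dual to a smooth divisor.

On the symplectic side, call a closed symplectic manifold $(X,\omega)$ \emph{integral} if $[\omega]$ lies in the image of $H^2(X;\ZZ)$. Donaldson \cite{Don96} proved that on such a manifold $k[\omega]$ is dual to a symplectic submanifold for all large $k$. His threshold for $k$ depends on the geometry of an auxiliary almost K\"ahler metric. We are concerned with the least $k$ that works.

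\begin{definition}\label{def:degree}
Let $(X,\omega)$ be a closed connected integral symplectic $4$-manifold. A \textbf{Donaldson divisor of degree $k$} is a closed embedded symplectic surface, oriented by $\omega$, whose real homology class is Poincar\'e dual to $k[\omega]$. The \textbf{Donaldson degree} $d(X,\omega)$ is the least positive integer $k$ for which one exists.
\end{definition}

The surface need not be connected or approximately holomorphic, and nothing is assumed about its complement. Lower bounds for $d(X,\omega)$ therefore apply to the more restrictive definitions as well. We write $K_\omega=-c_1(X,\omega)$ for the symplectic canonical class.

\begin{example}\label{example:Kahler}
Suppose that an integral form $\omega$ is of K\"ahler type, that is, compatible with an integrable complex structure. Then $[\omega]$ is the Chern class of an ample line bundle, and Theorem~\ref{thm:KM} bounds $d(X,\omega)$ in terms of $[\omega]^2$ and $K_\omega\cdot[\omega]$.
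\end{example}

Symplectic surfaces are much more plentiful than complex curves, so one might hope for an even better statement in the symplectic category. The problem of making Donaldson's theorem effective thus has a strong and a weak form.

\begin{question}[Universal bound]\label{question:universal}
Is there an integer $k_0$ such that $d(X,\omega)\leq k_0$ for every closed integral symplectic $4$-manifold? Can one take $k_0=1$?
\end{question}

\begin{question}[Symplectic version of Matsusaka's theorem]\label{question:Matsusaka}
Is $d(X,\omega)$ bounded by a function of $[\omega]^2$ and $K_\omega\cdot[\omega]$?
\end{question}

\subsection{Symplectic surfaces in a prescribed class}
The degree enters many uses of Donaldson's theorem. It determines the genus of the Lefschetz pencils in \cite{Don99}, the degree of the branched coverings in \cite{Auroux}, and the threshold in Biran's packing stability theorem \cite{Biran}.

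Several facts point towards positive answers. Li \cite{Li05} showed that every integral class of positive area has an immersed symplectic representative, which can be taken embedded in dimension at least six. In dimension four with $b_2^+=1$, Seiberg--Witten wall crossing produces embedded symplectic surfaces under numerical hypotheses on the class; see \cite{LiLiu}. When $b_2^+>1$, Taubes \cite{Taubes} proved that $|B\cdot[\omega]|\leq K_\omega\cdot[\omega]$ for every basic class $B$. Consequently the genus that the adjunction formula assigns to $k[\omega]$ satisfies all the Seiberg--Witten adjunction inequalities of $X$, already for $k=1$.

In the other direction, Hamilton \cite{Hamilton} found an obstruction to representing certain homology classes by possibly disconnected symplectic surfaces. We are not aware of an earlier answer to either question above.

\subsection{Holomorphically tamed forms}
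Following Li and Ning \cite{LiNing}, a symplectic form is \emph{holomorphically tamed} if it tames an integrable complex structure. They prove that such forms are of K\"ahler type when $b_2^+=1$, and on the K3 surface and $\mathbb T^4$. Example~\ref{example:Kahler} therefore covers these cases.

Their work rests on the fact that taming is an open and convex condition which is insensitive to the $(2,0)$-part of a form. We take this idea from them, together with an observation of Dr\u{a}ghici \cite{Draghici} that is recalled in their introduction. If $\kappa$ is a K\"ahler form and $\phi$ is a nonzero holomorphic $2$-form, then
\[
\kappa+t\re\phi
\]
is symplectic for every $t\in\RR$. Its class goes to infinity with $t$, while its pairing with the canonical class stays constant.

Dr\u{a}ghici compared this with the Hodge index theorem. We compare it instead with the lower bounds on the genus that come from the fundamental group, due to Kneser \cite{Kneser} and to Gromov and Thurston \cite{Gromov}. These bounds are linear in the class. They contradict the adjunction formula once its quadratic term has been made small, which we achieve by passing to covers on which the class becomes divisible. Covers of this kind were used by Pardini \cite{Pardini} to prove the Severi inequality.

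\subsection{Main results}\label{section:main results}
Let $\Sigma_g$ denote the closed oriented surface of genus $g$. Our first result answers Questions~\ref{question:universal} and~\ref{question:Matsusaka} in the negative.

\begin{theorem}\label{thm:main1}
There is a positive integer $V$ such that, for all sufficiently large integers $m$, the manifold $X_m=\Sigma_{m^2+1}\times\Sigma_{m^2+2}$ carries an integral symplectic form $\omega_m$ with the following properties:
\begin{enumerate}
\item $[\omega_m]^2=V$ and $K_{\omega_m}\cdot[\omega_m]=2$;
\item $\omega_m$ is joined to a product K\"ahler form by a path of symplectic forms;
\item $d(X_m,\omega_m)\geq 2m^2/V$.
\end{enumerate}
\end{theorem}

In particular, for $k<2m^2/V$ there is no Lefschetz pencil on $X_m$ whose fibers are symplectic and dual to $k[\omega_m]$. Since $c_1^2(X_m)=8m^2(m^2+1)$, any bound that is also allowed to involve $c_1^2$ must grow at least like $\sqrt{c_1^2}$.

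The forms $\omega_m$ tame the product complex structure near a canonical curve, but not everywhere. If one does not insist on fixing the intersection numbers, globally tamed forms suffice, and the growth rate of the degree can be determined.

\begin{theorem}\label{thm:main2}
There are a compact complex ball quotient surface $Y$, constants $c,C>0$, and for every $m\geq 1$ a connected finite unbranched cover $Y_m\to Y$ with an integral symplectic form $\sigma_m$ taming its complex structure, such that
\[
cm^2\leq d(Y_m,\sigma_m)\leq Cm^2.
\]
\end{theorem}

Finally, we consider higher dimensions. A very ample line bundle provides a whole flag of smooth complete intersections, and Donaldson's theorem can be iterated in the same way. For a closed integral symplectic $2n$-manifold $(M,\Omega)$, a \emph{Donaldson flag of degrees $(k_1,\ldots,k_{n-1})$} is a chain of closed symplectic submanifolds
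\[
M=D_0\supset D_1\supset\cdots\supset D_{n-1},
\]
in which $D_j$ has codimension two in $D_{j-1}$ and is Poincar\'e dual there to the restriction of $k_j[\Omega]$, with $k_j$ a positive integer.

\begin{theorem}\label{thm:main3}
For every $n\geq 2$ there is a sequence of closed connected integral symplectic $2n$-manifolds $(M_m,\Omega_m)$ such that $[\Omega_m]^n$ and $K_{\Omega_m}\cdot[\Omega_m]^{n-1}$ do not depend on $m$, while every Donaldson flag in $M_m$ satisfies
\[
k_1+\cdots+k_{n-1}\geq \frac{4m^2}{nV}.
\]
\end{theorem}

The constant $V$ comes from a compactness argument and is not computed. Our obstruction depends on the fundamental group and says nothing about simply connected manifolds. We also do not decide Question~\ref{question:universal} for forms of K\"ahler type, or for a single hypersurface in dimension at least six.

\medskip
\noindent\textbf{Organization of the paper.}
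Section~\ref{section:prep} recalls the facts about tamed forms that we need and derives the lower bound for the Donaldson degree. Section~\ref{section:negative} applies it to negatively curved surfaces, where Dr\u{a}ghici's forms can be used directly. Section~\ref{section:products} contains the main construction. There we produce symplectic forms that are only required to be tame near a canonical curve, and lift them to products of curves. The theorems above are deduced in Section~\ref{section:proof}.

\section{Preparations}\label{section:prep}

\subsection{Tamed forms}
A real $2$-form $\omega$ \emph{tames} $J$ on a set if $\omega(v,Jv)>0$ for all nonzero tangent vectors $v$ at points of that set. Such a form is nondegenerate there. If a closed form $\omega$ tames $J$ everywhere, then $K_\omega=K_J$. The class $K_\omega$ is also constant along paths of symplectic forms.

\begin{lemma}\label{lem:tame}
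Let $(X,J)$ be a compact connected K\"ahler surface and let $\phi$ be a nonzero holomorphic $2$-form.
\begin{enumerate}
\item If $\omega$ tames $J$ on a set, then so does $\omega+\re\phi$.
\item The $4$-form $(\re\phi)^2$ is positive wherever $\phi\neq0$. In particular, $[\re\phi]^2>0$.
\item The class $[\re\phi]$ is orthogonal to $H^{1,1}(X;\RR)$. In particular, $K_J\cdot[\re\phi]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A form of type $(2,0)$ vanishes on every complex tangent line, which gives (1). Item (2) follows from $(\re\phi)^2=\frac12\phi\wedge\overline\phi$. Item (3) holds because forms of type $(3,1)$ and $(1,3)$ vanish on a complex surface.
\end{proof}

\subsection{Genus bounds from the fundamental group}
It is convenient to name the property that we use.

\begin{definition}\label{def:Kneser}
A class $\beta\in H^2(M;\RR)$ on a manifold $M$ is a \textbf{Kneser class} if
\[
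|\langle u^*\beta,[S]\rangle|\leq 2g-2
\]
for every continuous map $u:S\to M$ from a closed connected oriented surface of genus $g\geq1$.
\end{definition}

The pullback of a Kneser class under any continuous map is again a Kneser class. There are two classical sources of such classes.

\begin{lemma}[\cite{Kneser,Gromov,InoueYano}]\label{lem:Kneser}
\leavevmode
\begin{enumerate}
\item If $h\geq 1$ and $s$ generates $H^2(\Sigma_h;\ZZ)$, then $(2h-2)s$ is a Kneser class.
\item If $M$ is a closed Riemannian manifold of negative sectional curvature, then every class in $H^2(M;\RR)$ has a positive multiple that is a Kneser class.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) restates Kneser's inequality: a map $u:\Sigma_g\to\Sigma_h$ with $g,h\geq1$ satisfies $|\deg u|\,(h-1)\leq g-1$.

For (2) we recall the straightening argument. Scale the metric so that the curvature is at most $-1$, and let $\eta$ be a closed $2$-form of comass at most $1/(2\pi)$. The fundamental class of a surface $S$ of genus $g\geq 1$ is represented by a cycle made of $4g-2$ triangles. Straightening the images of these triangles under $u:S\to M$ preserves the homology class, and each straight triangle has area at most $\pi$. Hence
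\[
|\langle u^*[\eta],[S]\rangle|\leq 2g-1.
\]
Apply this to a connected $\ell$-fold cover of $S$, which has genus $\ell(g-1)+1$. Dividing by $\ell$ and letting $\ell\to\infty$ improves the right-hand side to $2g-2$. So $[\eta]$ is a Kneser class. Every closed $2$-form has a positive multiple with the required comass.
\end{proof}

\subsection{A lower bound for the Donaldson degree}

\begin{lemma}\label{lem:lower bound}
Let $(M,\Omega)$ be a closed connected integral symplectic $2n$-manifold with $n\geq 2$ and $\pi_2(M)=0$, and let $\beta$ be a Kneser class. Then every Donaldson flag satisfies
\[
k_1+\cdots+k_{n-1}\geq\frac{(\beta-K_\Omega)\cdot[\Omega]^{n-1}}{[\Omega]^n}.
\]
In particular, when $n=2$,
\begin{equation}\label{eq:lower bound}
d(M,\Omega)\geq\frac{(\beta-K_\Omega)\cdot[\Omega]}{[\Omega]^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $S=D_{n-1}$ and $P=k_1\cdots k_{n-1}$. The surface $S$ is Poincar\'e dual in $M$ to $P[\Omega]^{n-1}$. As a symplectic vector bundle, $TM|_S$ is the sum of $TS$ and the restrictions of the normal bundles of $D_j$ in $D_{j-1}$. The $j$-th normal bundle has real Chern class $k_j[\Omega]$. This gives the adjunction formula
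\[
-\chi(S)=P\Big(K_\Omega+\sum_jk_j[\Omega]\Big)\cdot[\Omega]^{n-1}.
\]

Every component $S_i$ of $S$ has positive symplectic area. Since $\pi_2(M)=0$, none of them is a sphere. Definition~\ref{def:Kneser} therefore applies to each component, and
\[
P\,\beta\cdot[\Omega]^{n-1}=\sum_i\langle\beta,[S_i]\rangle\leq-\sum_i\chi(S_i)=-\chi(S).
\]
Combining the two displays and dividing by $P[\Omega]^n>0$ proves the lemma.
\end{proof}

The right-hand side of \eqref{eq:lower bound} is unchanged when $\Omega$ and $\beta$ are pulled back to a finite cover. It is multiplied by $r$ when $\Omega$ is divided by $r$. Our task is thus to find a form for which it is positive, and covers on which the class of that form is highly divisible.

\section{Surfaces of negative curvature}\label{section:negative}

In negative curvature the class $[\re\phi]$ itself is a multiple of a Kneser class. Divisibility will come from the Albanese torus.

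\begin{theorem}\label{thm:negative}
Let $(Y,J)$ be a compact connected K\"ahler surface that admits a Riemannian metric of negative sectional curvature and a holomorphic immersion $\alpha:Y\to A$ into a complex torus. Then there are constants $c,C>0$, and for every $m\geq1$ a connected finite unbranched cover $Y_m\to Y$ with an integral symplectic form $\sigma_m$ taming the lift of $J$, such that $cm^2\leq d(Y_m,\sigma_m)\leq Cm^2$.
\end{theorem}

\begin{proof}
Since $\alpha$ is an immersion, there is a translation-invariant holomorphic $2$-form $\Phi$ on $A$ with $\phi:=\alpha^*\Phi\neq0$. By Lemma~\ref{lem:Kneser}~(2), the class $\beta=e[\re\phi]$ is a Kneser class for some $e>0$.

Let $\tau_0$ be a translation-invariant K\"ahler form on $A$, and put $\tau_t=\tau_0+t\re\Phi$. Every $\tau_t$ tames the complex structure of $A$. By Lemma~\ref{lem:tame},
\[
(\beta-K_J)\cdot[\alpha^*\tau_t]=et\,[\re\phi]^2-K_J\cdot[\alpha^*\tau_0],
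\]
which is positive for large $t$. Hence the translation-invariant $2$-forms $\tau$ that tame the complex structure of $A$ and satisfy $(\beta-K_J)\cdot[\alpha^*\tau]>0$ form a nonempty open cone in $H^2(A;\RR)$. Choose an integral form $\tau$ in this cone, and set $\sigma=\alpha^*\tau$. Because $\alpha$ is a holomorphic immersion, $\sigma$ tames $J$. So $\sigma$ is an integral symplectic form with $K_\sigma=K_J$. Define
\[
c=\frac{(\beta-K_J)\cdot[\sigma]}{[\sigma]^2}>0,\qquad C=d(Y,\sigma).
\]
The number $C$ is finite by Donaldson's theorem.

Let $Y_m$ be a connected component of $\{(y,z)\in Y\times A\,|\,\alpha(y)=mz\}$, with projections $p_m:Y_m\to Y$ and $\alpha_m:Y_m\to A$. The map $p_m$ is a finite unbranched cover. Multiplication by $m$ on $A$ pulls $\tau$ back to $m^2\tau$, so
\[
\sigma_m:=\alpha_m^*\tau=m^{-2}p_m^*\sigma.
\]
The first expression shows that $\sigma_m$ is integral, and the second that it tames the lift of $J$. The manifold $Y_m$ is aspherical by the Cartan--Hadamard theorem. Inequality \eqref{eq:lower bound}, applied with the Kneser class $p_m^*\beta$, gives $d(Y_m,\sigma_m)\geq cm^2$.

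For the upper bound, the preimage under $p_m$ of a Donaldson divisor of degree $C$ in $(Y,\sigma)$ is a Donaldson divisor of degree $Cm^2$ in $(Y_m,\sigma_m)$.
\end{proof}

Surfaces satisfying these hypotheses are known to exist. The following lemma appears in \cite{LIP}, where it is traced back to Eyssidieux. We include the short argument.

\begin{lemma}\label{lem:Albanese}
There is a torsion-free cocompact lattice $\Pi<\operatorname{PU}(2,1)$ such that the Albanese map of the ball quotient $\Pi\backslash\BB^2$ is an immersion.
\end{lemma}

\begin{proof}
By Kazhdan \cite{Kazhdan}, there is a torsion-free cocompact arithmetic lattice $\Gamma<\operatorname{PU}(2,1)$ with $b_1(\Gamma)>0$. Let $\mathcal V$ be the space of holomorphic $1$-forms on $\BB^2$ that are invariant under some finite index subgroup of $\Gamma$. It is nonzero by Hodge theory. It is preserved by the commensurator of $\Gamma$, which is dense in $\operatorname{PU}(2,1)$ because $\Gamma$ is arithmetic.

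The complex tangent lines on which all forms in $\mathcal V$ vanish make up a proper closed subset of $\PP(T\BB^2)$. This subset is invariant under the commensurator, hence under $\operatorname{PU}(2,1)$. That group acts transitively on $\PP(T\BB^2)$, so the subset is empty.

Take a compact set $Q\subseteq\PP(T\BB^2)$ whose $\Gamma$-translates cover $\PP(T\BB^2)$, and finitely many forms in $\mathcal V$ with no common zero on $Q$. Their $\Gamma$-orbits are finite. The union of these orbits has no common zero on $\PP(T\BB^2)$, and is fixed elementwise by a finite index subgroup $\Pi$ of $\Gamma$. Thus no nonzero tangent vector of $\Pi\backslash\BB^2$ is annihilated by all holomorphic $1$-forms, which means that the Albanese map is an immersion.
\end{proof}

\section{Products of curves}\label{section:products}

To keep $[\omega]^2$ and $K_\omega\cdot[\omega]$ fixed, we work with products of curves, whose covers are explicit. Here the useful Kneser classes come from the two factors. They are orthogonal to $[\re\phi]$, and they give no information on a form taming the product complex structure. We therefore have to leave the tamed cone.

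\subsection{Forms tamed near a canonical curve}
The form $\re\phi$ is already nondegenerate away from the zeros of $\phi$. So tameness is only needed near those zeros, and if they form a smooth connected curve, this imposes just one inequality on nearby classes.

\begin{theorem}\label{thm:near}
Let $(X,J,\kappa)$ be a compact connected K\"ahler surface whose canonical bundle is ample and globally generated, and let $\phi$ be a nonzero holomorphic $2$-form. There is an open neighborhood $U$ of $[\re\phi]$ in $H^2(X;\RR)$ with the following property. Every class $a\in U$ with $K_J\cdot a>0$ is represented by a symplectic form that is joined to $\kappa$ by a path of symplectic forms.
\end{theorem}

Holomorphic $2$-forms were used by Lee and Parker \cite{LeeParker} to localize Gromov--Witten theory to a canonical curve, and the proof below is a localization in a similar spirit. A different way of making a holomorphic curve acquire negative area, for curves of negative square, is due to Li and Usher \cite{LiUsher}.

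In our application the zero set of $\phi$ is reducible. The first step is to smooth it without changing the class $[\re\phi]$.

\begin{lemma}\label{lem:smoothing}
In the situation of Theorem~\ref{thm:near}, there are a holomorphic $2$-form $\psi$, an exact real $2$-form $\xi$, an open set $W\subseteq X$ and a number $t>0$ such that the forms $\rho_s=\re\phi+s\xi$, for $s\in[0,t]$, satisfy the following.
\begin{enumerate}
\item $\rho_s=\re(\phi+s\psi)$ on $W$.
\item $\rho_s^2>0$ on $X\setminus W$.
\item The form $\phi+t\psi$ vanishes transversally, and its zero set is a connected curve $D$ contained in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bertini's theorem there is a holomorphic $2$-form $\psi$ that vanishes transversally. The sections that fail to do so form a Zariski closed cone in $H^0(X,K_X)$. Hence $r\phi+\psi$ vanishes transversally for all but finitely many $r\in\CC$, and so $\phi+t\psi$ does for all but finitely many $t$. Its zero set is then nonempty and connected, being an ample divisor on a surface.

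Let $Z$ be the zero set of $\phi$. Since the pair $(X,Z)$ can be triangulated, $Z$ is a deformation retract of an open neighborhood $W_1$. The group $H_2(W_1;\RR)\cong H_2(Z;\RR)$ is spanned by the classes of the irreducible components of $Z$. These are complex curves, so $\psi$ integrates to zero over each of them. Therefore $\re\psi=d\lambda$ on $W_1$ for some real $1$-form $\lambda$.

Choose a function $\chi$ with compact support in $W_1$ that equals $1$ on an open neighborhood $W$ of $Z$, and put $\xi=d(\chi\lambda)$. Then (1) holds. On the compact set $X\setminus W$ the form $\phi$ has no zeros, and $(\re\phi)^2>0$. For all small $s$ we thus have $\rho_s^2>0$ and $\phi+s\psi\neq0$ at every point of $X\setminus W$. Any sufficiently small $t>0$ outside the finite exceptional set gives (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
We keep the notation of Lemma~\ref{lem:smoothing}. The closed form $\rho_t$ represents $[\re\phi]$. By that lemma and Lemma~\ref{lem:tame}~(2), we have $\rho_t^2>0$ on $X\setminus D$. Choose open tubular neighborhoods $T$ and $T_1$ of $D$ with $\overline T\subseteq T_1\subseteq W$.

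Let $v_1,\ldots,v_r$ be a basis of the hyperplane $K_J^\perp\subseteq H^2(X;\RR)$. Since $D$ is connected, $H_2(T_1;\RR)$ is spanned by $[D]$. Since $D$ is dual to $K_J$, each $v_j$ vanishes on $[D]$. A closed form representing $v_j$ is therefore exact on $T_1$. Subtracting the differential of a cut-off primitive, we obtain a closed representative $\eta_j$ of $v_j$ that vanishes on $T$.

For $(\epsilon,x)\in\RR\times\RR^r$, consider the closed form
\[
\omega_{\epsilon,x}=\rho_t+\epsilon\kappa+\sum_{j=1}^rx_j\eta_j.
\]
As $\rho_t^2>0$ on the compact set $X\setminus T$, there is $\delta>0$ such that $\omega_{\epsilon,x}$ is nondegenerate on $X\setminus T$ whenever $|\epsilon|<\delta$ and $|x|<\delta$. On $T$ we have
\[
\omega_{\epsilon,x}=\re(\phi+t\psi)+\epsilon\kappa,
\]
which tames $J$ for every $\epsilon>0$, however small. Hence $\omega_{\epsilon,x}$ is symplectic for $0<\epsilon<\delta$ and $|x|<\delta$.

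Because $K_J\cdot[\kappa]>0$, the classes $[\kappa],v_1,\ldots,v_r$ form a basis of $H^2(X;\RR)$. Thus
\[
U=\{[\omega_{\epsilon,x}]\,|\,|\epsilon|<\delta,\ |x|<\delta\}
\]
is an open neighborhood of $[\re\phi]$. Moreover, $K_J\cdot[\omega_{\epsilon,x}]=\epsilon K_J\cdot[\kappa]$. So the classes in $U$ that are positive on $K_J$ are exactly those with $\epsilon>0$, and all of them are symplectic.

It remains to join these forms to $\kappa$. By Lemma~\ref{lem:smoothing}~(2) and compactness, there is $\epsilon_0\in(0,\delta)$ such that $\rho_s+\epsilon_0\kappa$ is nondegenerate on $X\setminus W$ for all $s\in[0,t]$. These forms tame $J$ on $W$, so they are symplectic. Starting from $\omega_{\epsilon,x}$, first move the parameters linearly to $(\epsilon_0,0)$, which leads to $\rho_t+\epsilon_0\kappa$. Next decrease $s$ from $t$ to $0$, which leads to $\re\phi+\epsilon_0\kappa$. This form tames $J$ everywhere, and so does every form on the segment joining it to $\kappa$.
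\end{proof}

The neighborhood $U$ does not shrink as $K_J\cdot a$ tends to zero. This is what will allow us to keep $K_\omega\cdot[\omega]$ bounded in a sequence of covers.

\subsection{The covers and the classes}\label{section:covers}
Let $E=\CC/\ZZ[i]$, and let $f:B\to E$ be a double cover branched at two points. The curve $B$ has genus two. Put $\theta=f^*dz$. For a nonzero Gaussian integer $\mu$, define
\[
B_\mu=\{(b,z)\in B\times E\,|\,f(b)=\mu z\}.
\]
The projection $q_\mu:B_\mu\to B$ is an unbranched cover of degree $|\mu|^2$. The projection $f_\mu:B_\mu\to E$ is a double cover branched at $2|\mu|^2$ points. Hence $B_\mu$ is a smooth connected curve of genus $|\mu|^2+1$. The form $\theta_\mu=f_\mu^*dz$ satisfies $q_\mu^*\theta=\mu\theta_\mu$.

For a positive integer $m$, we use the two multipliers $m$ and $m+i$. Their ratio tends to $1$, and their norms differ by exactly $1$. Set
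\[
X=B\times B,\qquad X_m=B_m\times B_{m+i},\qquad p_m=q_m\times q_{m+i}:X_m\to X.
\]
Then $X_m$ is diffeomorphic to $\Sigma_{m^2+1}\times\Sigma_{m^2+2}$. Consider the holomorphic $2$-forms
\[
\phi=\operatorname{pr}_1^*\theta\wedge\operatorname{pr}_2^*\theta\ \text{ on }X,\qquad
\phi_m=\operatorname{pr}_1^*\theta_m\wedge\operatorname{pr}_2^*\theta_{m+i}\ \text{ on }X_m.
\]
Let $s_1,s_2\in H^2(X;\RR)$ be the pullbacks of the positive integral generators of the top cohomology of the two factors. Let $\hat s_1,\hat s_2$ be the corresponding classes on $X_m$. We have
\begin{equation}\label{eq:pullback}
p_m^*\phi=m(m+i)\phi_m,\qquad p_m^*s_1=m^2\hat s_1,\qquad p_m^*s_2=(m^2+1)\hat s_2,
\end{equation}
and
\begin{equation}\label{eq:canonical}
K_X=2s_1+2s_2,\qquad K_{X_m}=2m^2\hat s_1+2(m^2+1)\hat s_2.
\end{equation}
For a positive integer $N$, define
\[
a_{N,m}=N[\re\phi_m]+\hat s_1-\hat s_2,\qquad \beta_m=2(m^2+1)\hat s_2.
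\]

\begin{lemma}\label{lem:numbers}
The class $a_{N,m}$ is integral, $\beta_m$ is a Kneser class, and
\[
a_{N,m}^2=8N^2-2,\qquad K_{X_m}\cdot a_{N,m}=2,\qquad(\beta_m-K_{X_m})\cdot a_{N,m}=2m^2.
\]
\end{lemma}

\begin{proof}
In coordinates $z_j=x_j+iy_j$ on $E\times E$, the form
\[
\re(dz_1\wedge dz_2)=dx_1\wedge dx_2-dy_1\wedge dy_2
\]
represents an integral class of square $2$. Its pullback under the degree four map $f_m\times f_{m+i}$ is $\re\phi_m$. So $[\re\phi_m]$ is integral of square $8$, and it is orthogonal to $\hat s_1$ and $\hat s_2$. The three equalities now follow from \eqref{eq:canonical} and the relations $\hat s_1^2=\hat s_2^2=0$ and $\hat s_1\cdot\hat s_2=1$. Finally, $B_{m+i}$ has genus $m^2+2$, so $\beta_m$ is the pullback of the Kneser class in Lemma~\ref{lem:Kneser}~(1).
\end{proof}

\begin{lemma}\label{lem:symplectic}
There is a positive integer $N$ such that, for all sufficiently large $m$, the class $a_{N,m}$ is represented by a symplectic form that is joined to a product K\"ahler form on $X_m$ by a path of symplectic forms.
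\end{lemma}

\begin{proof}
The canonical bundle of a curve of genus two is ample and globally generated, and hence so is that of $X$. Apply Theorem~\ref{thm:near} to $X$, the form $\phi$ and a product K\"ahler form $\kappa$. Let $U$ be the resulting neighborhood of $[\re\phi]$, and fix $N$ so large that
\[
b_\infty:=[\re\phi]+\frac1N(s_1-s_2)\in U.
\]
Consider the classes
\[
b_m=\Big[\re\Big(\frac{m}{m+i}\,\phi\Big)\Big]+\frac1N\Big(s_1-\frac{m^2}{m^2+1}\,s_2\Big)\in H^2(X;\RR).
\]
They converge to $b_\infty$, so $b_m\in U$ for all large $m$. By \eqref{eq:canonical} and Lemma~\ref{lem:tame}~(3),
\[
K_X\cdot b_m=\frac{2}{N(m^2+1)}>0.
\]
Theorem~\ref{thm:near} therefore gives a symplectic form $\omega_m'$ in the class $b_m$, together with a path of symplectic forms from $\omega_m'$ to $\kappa$. By \eqref{eq:pullback},
\[
p_m^*b_m=m^2[\re\phi_m]+\frac{m^2}{N}(\hat s_1-\hat s_2)=\frac{m^2}{N}\,a_{N,m}.
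\]
Since $p_m$ is unbranched, $Nm^{-2}p_m^*\omega_m'$ is a symplectic form in the class $a_{N,m}$. The lifted and rescaled path joins it to the product K\"ahler form $Nm^{-2}p_m^*\kappa$.
\end{proof}

\begin{rmk}
The class $a_{N,m}$ takes the value $-1$ on the holomorphic curves $\{\mathrm{pt}\}\times B_{m+i}$, and $2m^2$ of these curves lie in the zero set of $\phi_m$. No form in this class can be tame near that zero set, which is why Lemma~\ref{lem:smoothing} is needed. After smoothing, only the total area of the canonical curve has to be positive.
\end{rmk}

\section{Proofs of theorems in Section \ref{section:main results}}\label{section:proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Take $N$ from Lemma~\ref{lem:symplectic} and put $V=8N^2-2$. For large $m$, let $\omega_m$ be the symplectic form in the class $a_{N,m}$ provided by that lemma. It satisfies (2), and hence $K_{\omega_m}=K_{X_m}$. Lemma~\ref{lem:numbers} shows that $\omega_m$ is integral and satisfies (1). Since $X_m$ is aspherical, \eqref{eq:lower bound} applies with the Kneser class $\beta_m$. It gives
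\[
d(X_m,\omega_m)\geq\frac{(\beta_m-K_{X_m})\cdot a_{N,m}}{a_{N,m}^2}=\frac{2m^2}{V},
\]
which is (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $Y$ be the ball quotient from Lemma~\ref{lem:Albanese}. Its complex hyperbolic metric is K\"ahler and has negative sectional curvature. Apply Theorem~\ref{thm:negative} to its Albanese map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Let $(X_m,\omega_m)$ be as in the proof of Theorem~\ref{thm:main1}. Put $M_m=X_m\times\mathbb T^{2n-4}$ and $\Omega_m=\omega_m+\tau$, where $\tau$ is the standard symplectic form on a product of $n-2$ tori of area one. Then $M_m$ is aspherical, $\Omega_m$ is integral, and $K_{\Omega_m}$ is the pullback of $K_{\omega_m}$. Since $\tau^{n-2}$ has integral $(n-2)!$, we have
\[
[\Omega_m]^n=\frac{n!}{2}\,V,\qquad x\cdot[\Omega_m]^{n-1}=(n-1)!\;x\cdot[\omega_m]
\]
for every class $x$ pulled back from $H^2(X_m;\RR)$, where the last product is computed in $X_m$. In particular, $K_{\Omega_m}\cdot[\Omega_m]^{n-1}=2(n-1)!$. The pullback of $\beta_m$ is a Kneser class on $M_m$, so Lemmas~\ref{lem:lower bound} and~\ref{lem:numbers} give
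\[
k_1+\cdots+k_{n-1}\geq\frac{2m^2\,(n-1)!}{n!\,V/2}=\frac{4m^2}{nV}.\qedhere
\]
\end{proof}

\vspace{-2em}
\begingroup
\renewcommand{\section}[2]{}%
\endgroup

\end{document}
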